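\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}
\newtheorem*{remark}{Remark}
\newtheorem*{examples}{Examples}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\Dec{\operatorname{Dec}}
\newcommand\PP{\mathcal P}

\begin{document}

\title[Decoupling Associated to Convex Hypersurfaces]
{Decoupling Associated to Convex Hypersurfaces:\\ $\ell^2$ Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the $\ell^2$ decoupling inequality for the graph of an arbitrary
smooth convex function, in every dimension and with no curvature or finite
type hypothesis. If the Hessian has maximal rank $r$, the inequality holds in
$L^p$ for $2\le p\le 2(r+2)/r$, and this range is sharp. We give applications
to exponential sums and to local smoothing.
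\end{abstract}
\maketitle

\section{Introduction}

This paper concerns $\ell^2$ decoupling for convex hypersurfaces in
$\R^{n+1}$ whose curvature may vanish. Let $B$ be the closed unit ball of
$\R^n$ and let $\varphi$ be a smooth convex function on $3B$. Put
$$
\varphi_x(h)=\varphi(x+h)-\varphi(x)-\nabla\varphi(x)\cdot h
$$
and
$$
d(x,y)=\varphi_x(y-x)+\varphi_y(x-y)
=(\nabla\varphi(x)-\nabla\varphi(y))\cdot(x-y).
$$
We call a set $S$ \emph{$\delta$-flat} if it is convex and $d\le\delta$ on
$S\times S$. Up to a factor $2$, this says that the graph over $S$ stays
within $\delta$ of each of its tangent planes. Let
$$
N_\delta(S)=\{(y,t)\mid y\in S,\ |t-\varphi(y)|\le\delta\}.
$$
Given a family of $\delta$-flat sets $S$, and Schwartz functions $f_S$ on
$\R^{n+1}$ with $\widehat{f_S}$ supported in $N_\delta(S)$, we ask whether
\begin{equation}\label{1.1}
\Big\|\sum_S f_S\Big\|_{p}\le C\delta^{-\epsilon}
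\Big(\sum_S\|f_S\|_{p}^2\Big)^{1/2}.
\end{equation}
Throughout, $p_r=2(r+2)/r$.

Inequalities of this kind go back to Wolff \cite{W}. Bourgain and Demeter
\cite{BD} proved \eqref{1.1} for $2\le p\le p_n$ when the Hessian of
$\varphi$ is positive definite and the sets are cubes of side about
$\delta^{1/2}$. They also treated the light cone. When the curvature
vanishes, the size and orientation of the flat sets change from point to
point. Plane curves were treated by Yang \cite{Y} and, without smoothness, by
Roy \cite{R}. In $\R^3$, after the work \cite{BDK} on surfaces of revolution,
Li and Yang \cite{LY1} obtained \eqref{1.1} for all smooth convex surfaces;
see \cite{GMO} for the nonconvex case. In \cite{LY2} Li and Yang take up
decoupling for smooth hypersurfaces in all dimensions. They treat $\R^4$, and
their general result beyond $\R^4$ is conditional. The unconditional results
known to us in higher dimensions require special structure, such as
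separation of variables \cite{GLZZ}, radial symmetry or homogeneity.

We settle the problem for smooth convex hypersurfaces in every dimension.

\begin{theorem}\label{T1}
Suppose the Hessian of $\varphi$ has rank at most $r$ everywhere,
$1\le r\le n$. Let $2\le p\le p_r$ and $\epsilon>0$. There is a constant $C$
such that for each $0<\delta\le1$ the ball $B$ can be covered by
$\delta$-flat parallelepipeds contained in $2B$, with no point in more than
$C$ of them, for which \eqref{1.1} holds.
\end{theorem}

The particular covering does not matter. The inequality holds for any family
of flat sets which does not subdivide a flat set.

\begin{theorem}\label{T2}
Let $\varphi,r,p,\epsilon$ be as in Theorem \ref{T1}. Consider a finite
family of $\delta$-flat subsets of $B$, $0<\delta\le1$, such that no
$\delta$-flat set meets more than $N$ of its members. Then \eqref{1.1} holds
with $CN^{1/2}$ in place of $C$. If the Hessian has rank $r$ at an interior
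point of $B$, this assertion fails for every $p>p_r$.
\end{theorem}

\begin{remarks}\hspace*{.2in}
\begin{itemize}
\item[(1)] For $r=n$ the only hypotheses are smoothness and convexity.
\item[(2)] The constant $C$ depends only on $n,p,\epsilon$ and a bound for
finitely many derivatives of $\varphi$. It comes from a compactness argument
and is not explicit.
\item[(3)] Theorem \ref{T1} remains true for a function which is smooth and
convex only on the closed cube to be covered. See the appendix.
\item[(4)] We make no claim about nonconvex hypersurfaces, or about convex
hypersurfaces which are not smooth.
\end{itemize}
\end{remarks}

\begin{examples}\hspace*{.2in}
\begin{itemize}
\item[(1)] $\varphi(x)=\sum_{j\le n}x_j^4+\sum_{j<n}(x_j-x_{j+1})^4$ is of
finite type. For $n\ge3$ its curvature vanishes at points other than the
origin. Here $r=n$.
\item[(2)] A convex function which is homogeneous of degree $1$ has Hessian
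of rank at most $n-1$. So the cone over any smooth convex hypersurface,
however flat, decouples in the same range as the light cone.
\end{itemize}
\end{examples}

We give two applications. The first is a Strichartz estimate on the torus.

\begin{theorem}\label{T3}
Let $P$ be a real convex form on $\R^n$ which is positive away from the
origin. For $2\le p\le p_n$, $\epsilon>0$ and $N\ge1$,
$$
\Big\|\sum_{k\in\mathbb Z^n,\ |k|\le N}c_ke^{i(k\cdot x+tP(k))}
\Big\|_{L^p([0,2\pi]^n\times[0,1])}
\le CN^\epsilon\Big(\sum_k|c_k|^2\Big)^{1/2}.
$$
\end{theorem}

The second is a local smoothing estimate with no curvature hypothesis.

\begin{theorem}\label{T4}
Let $n\ge2$, and let $\varphi$ be convex on $\R^n$, positively homogeneous of
degree $1$ and smooth away from the origin. If $p_{n-1}\le p<\infty$ and
$s>(n-1)(\frac12-\frac1p)-\frac1p$, then
$$
\|e^{it\varphi(D)}f\|_{L^p(\R^n\times[0,1])}\le C\|(1-\Delta)^{s/2}f\|_p .
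$$
\end{theorem}

\begin{remark}
For quadratic $P$, and for $\varphi(\xi)=|\xi|$, these estimates are in
\cite{BD}. For $\varphi(\xi)=|\xi|$ the threshold for $s$ cannot be lowered.
\end{remark}

In section 2 we treat some model polynomials. Theorem \ref{T1} is proved in
section 3, and Theorems \ref{T2}, \ref{T3} and \ref{T4} in sections 4, 5
and 6.

Our starting point is the method by which Wainger, Wright and Ziesler
\cite{WWZ} study singular integrals on degenerate hypersurfaces. Following
Schulz \cite{Sc}, they use the subspaces
$$
E_\ell(z)=\{v\in\R^n\mid \varphi_z(sv)=O(|s|^{\ell+1})\text{ as }s\to0\}
$$
to pass to a mixed homogeneous polynomial, and then cut the domain along
level sets. Curvature is used only in the least flat directions, and the
other variables are carried along. There this is done at one point. We need
it at all points and scales. The new observation is that the rescalings of
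$\varphi$ near a point of finite type accumulate at convex polynomials with
degree bounds along a flag. Unless such a polynomial is a cylinder, it is
either exactly mixed homogeneous about some point or everywhere less
degenerate than $\varphi$ was. This permits an induction on the dimensions of
the $E_\ell$.

Several other ideas are borrowed. The geometry of $d$ is that of the caps of
Bruna, Nagel and Wainger \cite{BNW}. Dyadic shells adapted to Schulz's
polynomial were used by Iosevich and Sawyer \cite{IS}. Iterating a decoupling
inequality through approximations by a model surface is due to Pramanik and
Seeger \cite{PS}. The use of flat sets, and of Taylor polynomials on balls of
radius $\delta^\epsilon$, follows \cite{Y} and \cite{LY1}.

\section{Special Cases}

We first fix some notation. A finite set $X$ is \emph{$\delta$-separated} if
$d(x,y)\ge\delta$ for distinct $x,y\in X$. Let
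$$
\tau(x,\delta)=\{(y,t)\mid d(x,y)\le\delta,\ |t-\varphi(y)|\le\delta\}.
$$
We consider the inequality
\begin{equation}\label{2.1}
\Big\|\sum_{x\in X}f_x\Big\|_p\le
\Lambda\Big(\sum_{x\in X}\|f_x\|_p^2\Big)^{1/2},
\end{equation}
where $p\ge2$, $X$ is $\delta$-separated, and $f_x$ is a Schwartz function
with Fourier support in $\tau(x,A\delta)$. Let $\Dec(\varphi,W,\delta,A)$ be
the best $\Lambda$ when in addition $X\subset W$ and the Fourier supports lie
in $W\times\R$.

A convex polynomial $P$ on $\R^n$ \emph{decouples over} a compact set $K$ if,
for all $A\ge1$ and $\epsilon>0$, \eqref{2.1} holds with
$\Lambda=C\delta^{-\epsilon}$ for all $0<\delta\le1$ and $X\subset K$. Here
$C$ may depend on $P,K,A,p,\epsilon$. We say that $P$ \emph{decouples} if it
does so over every compact set.

Four elementary facts will be used repeatedly.
\begin{itemize}
\item[(a)] Suppose $\psi(u)=\eta^{-1}\varphi(z+Lu)$ plus an affine function,
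with $L$ linear and invertible. Then
$d_\psi(u,v)=\eta^{-1}d_\varphi(z+Lu,z+Lv)$. An affine change of the
frequency variables turns \eqref{2.1} for $(\varphi,\delta)$ into \eqref{2.1}
for $(\psi,\delta/\eta)$, with the same $\Lambda$.
\item[(b)] If \eqref{2.1} holds for Fourier supports in closed sets
$\tau_x\subset\R^{k+1}$, it holds for Fourier supports in
$\tau_x\times\R^m$. To see this, freeze the last $m$ variables and use
Minkowski's inequality.
\item[(c)] \eqref{2.1} always holds with $\Lambda=(\#X)^{1/2}$. On a compact
convex set $d(x,y)\le C|x-y|^2$, so $\#X$ is bounded when $\delta$ is bounded
below.
\item[(d)] If $P$ is strictly convex and $|e|=1$, then $d(x,x+se)/s$ is
positive and increasing for $s>0$. Hence, uniformly for $x$ in a compact set,
$\{y\mid d(x,y)\le\delta\}$ is bounded for bounded $\delta$ and shrinks to
$x$ as $\delta\to0$.
\end{itemize}

The one deep result we need is Theorem 1.1 of \cite{BD}, in the following
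form.

\smallskip
\noindent\emph{A convex polynomial on $\R^k$ decouples in $L^p$,
$2\le p\le p_k$, over any compact set on which its Hessian is positive
definite.}
\smallskip

\noindent In \cite{BD} the inequality is stated for a partition into caps of
diameter $\delta^{1/2}$. To get the form above, split $X$ into boundedly many
subsets, in each of which the sets $\tau(x,A\delta)$ lie in different cells
of a partition at scale $C\delta$. The proofs of our theorems use only the
polynomial $|x|^2$.

\begin{lemma}\label{L5}
Let $P(x)=|x'|^2+Q(x'')$, where $x'=(x_1,\dots,x_k)$,
$x''=(x_{k+1},\dots,x_n)$ and $0\le k<n$. Assume that $Q$ is a strictly
convex polynomial and that, for some $a_j>2$,
$$
Q(t^{1/a_{k+1}}x_{k+1},\dots,t^{1/a_n}x_n)=tQ(x''),\qquad t>0 .
$$
Let $2\le p\le p_n$. If $P$ decouples over every compact set disjoint from
$\{x''=0\}$, then $P$ decouples.
\end{lemma}

\begin{proof}
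We have $Q(0)=0$ and $\nabla Q(0)=0$, so $Q$ is positive away from $0$ and
has compact sublevel sets. Let $X$ be a $\delta$-separated subset of a
compact set. Split it along the level sets of $Q$ into the class
$Q(x'')\le\delta$ and the classes $\eta<Q(x'')\le2\eta$, where
$\eta=\delta,2\delta,4\delta,\dots$. There are $O(\log(2/\delta))$ nonempty
classes, so it suffices to treat one. For the first class put $\eta=\delta$.

Let $x$ belong to the class and let $(w,t)\in\tau(x,A\delta)$. Then
$2|w'-x'|^2\le A\eta$ and $d_Q(w'',x'')\le A\eta$. By homogeneity and (d),
$Q(w'')\le C\eta$. Therefore
$$
\big|t-|w'|^2\big|\le C\eta .
$$
Among the points $x'$ choose a maximal set $Y$ which is $\eta$-separated for
the function $|x'|^2$. Assign each $x$ to a $y\in Y$ with
$2|x'-y|^2\le\eta$. The sum of the $f_x$ assigned to $y$ has Fourier support
in $\tau'(y,C\eta)\times\R^{n-k}$, where $\tau'$ refers to $|x'|^2$. Since
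$p\le p_n\le p_k$, the theorem of Bourgain and Demeter and (b) separate these
sums with constant $C\eta^{-\epsilon}$. If $k=0$ there is only one sum and
this step is omitted.

Now fix $y$ and substitute $x'=y+\eta^{1/2}u'$ and $x_j=\eta^{1/a_j}u_j$ for
$j>k$. Then $P(x)$ equals $\eta P(u)$ plus an affine function. The points
assigned to $y$ become a $(\delta/\eta)$-separated subset of
$\{|u'|\le1,\ 1\le Q(u'')\le2\}$, so by (a) and the hypothesis they are
separated with constant $C(\eta/\delta)^\epsilon$. For the first class they
become a $1$-separated subset of $\{|u'|\le1,\ Q(u'')\le1\}$, and (c)
applies. The total constant is $C\delta^{-\epsilon}\log(2/\delta)$.
\end{proof}

Consider $x^2+y^2+z^4$. Its Hessian is positive definite off $z=0$, so
Lemma \ref{L5} shows that it decouples for $2\le p\le p_3$. For
$x^2+y^4+z^4$ the lemma leaves the points with $(y,z)\ne0$. Near the worst of
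these the polynomial is a perturbation of the previous example, up to an
affine change of variables, but it is no longer homogeneous. In general such
perturbations can move and split the degenerate points. The next section
begins by dealing with this difficulty.

\section{Proof of Theorem \ref{T1}}

Let $a=(a_1,\dots,a_n)$ be integers with $2\le a_1\le\dots\le a_n$. A
\emph{flag} is a chain of subspaces $V_1\subset\dots\subset V_n=\R^n$ with
$\dim V_j=j$. Let $\PP_a$ be the set of convex polynomials $P$ on $\R^n$ for
which there is a flag such that
$$
\partial_v^{a_j+1}P\equiv0\qquad\text{for all }v\in V_j,\ 1\le j\le n .
$$
These polynomials will appear as limits of rescalings.

Let $\varphi$ be smooth and convex on $z_0+B$. Let $W=z_0+\rho B$ with
$0<\rho\le\frac12$, and let $0<\delta\le1$. Assume that for some $M\ge1$ and
some flag,
\begin{align}
|\partial_v^m\varphi|&\le M
&&\text{for }|v|=1,\ 2\le m\le a_n+1,\label{3.1}\\
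|h|^{a_j}&\le M(\varphi_z(h)+\delta)
&&\text{for }z\in W,\ h\in V_j,\ |h|\le\rho .\label{3.2}
\end{align}
Condition \eqref{3.2} will be verified in two situations: near a point of
finite type, and for arbitrary $\varphi$ when $\rho$ is a small power of
$\delta$.

For $z\in W$ and $\eta\ge\delta$ consider the symmetric convex body
$$
G=\{h\mid |h|\le\rho,\ \varphi_z(h)\le\eta,\ \varphi_z(-h)\le\eta\}.
$$
By John's theorem there is a linear map $L=L_{z,\eta}$ with
$LB\subset G\subset\sqrt n\,LB$. We set
$$
\psi(u)=\psi_{z,\eta}(u)=\eta^{-1}\varphi_z(Lu),\qquad
W(z,\eta)=\{w\in W\mid d(w,z)\le\eta\}.
$$
Since $\|L\|\le\rho$, the function $\psi$ is defined for $|u|\le1/(2\rho)$.

\begin{lemma}\label{L6}
The following hold with constants depending only on $n,a,M$ and the
indicated parameters.
\begin{itemize}
\item[(1)] For each $A\ge1$ there is $R(A)\ge1$ with
$W(z,A\eta)\subset z+R(A)LB$.
\item[(2)] If $u\in L^{-1}V_j$ is a unit vector, then
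$|\partial_u^{a_j+1}\psi|\le2M^2\rho$. For $1\le R\le1/(2\rho)$, $\psi$ is
within $C_R\rho$ in $C^{a_n+1}(RB)$ of its Taylor polynomial of degree $a_n$
at $0$, and the coefficients of this polynomial are bounded.
\item[(3)] There is $A_1\ge1$ such that, for small $\rho$, the convex hull of
$W(z,\eta)$ is $A_1\eta$-flat. Moreover a $\sigma\eta$-separated subset of
$W(z,\eta)$, $0<\sigma\le1$, has at most $C\sigma^{-n/2}$ points.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Let $w\in W(z,A\eta)$, $h=(w-z)/2$ and $g(s)=\varphi_z(sh)$ for
$|s|\le1$. By convexity $0\le g\le A\eta$ on $[0,1]$. By \eqref{3.1} and the
case $j=n$ of \eqref{3.2},
$$
|g^{(a_n+1)}|\le M|h|^{a_n+1}\le M^2(A+1)\eta .
$$
So the Taylor polynomial of $g$ of degree $a_n$ is $O_A(\eta)$ on $[0,1]$,
and hence its coefficients are $O_A(\eta)$. Since $g(0)=g'(0)=0$, we get
$g(s)\le C_A\eta s^2$ for $|s|\le1$. Thus $c_Ah\in G$ for some $c_A>0$, which
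proves (1).

(2) The vector $h=Lu$ lies in $G\cap V_j$, so $|h|^{a_j}\le2M\eta$ and
$$
|\partial_u^{a_j+1}\psi|\le\eta^{-1}M|h|^{a_j+1}\le2M^2\rho .
$$
The case $j=n$ shows that all derivatives of $\psi$ of order $a_n+1$ are
$O(\rho)$. The rest follows from Taylor's theorem, because $0\le\psi\le1$ on
$B$.

(3) By (2),
\begin{equation}\label{3.3}
d_\psi(u,v)\le C_R|u-v|^2\qquad\text{for }u,v\in RB .
\end{equation}
Take $R=R(1)$ and use (1) and (a).
\end{proof}

In particular, if $w,x,y\in W$ and $\eta\ge\delta$, then
\begin{equation}\label{3.4}
d(w,x)\le\eta\ \text{ and }\ d(x,y)\le\eta\quad\text{imply}\quad
d(w,y)\le A_1\eta .
\end{equation}

The next lemma passes from individual polynomials, with no control of the
constants, to a uniform estimate.

\begin{lemma}\label{L7}
Suppose that every polynomial in $\PP_a$ whose Hessian has rank at most $r$
everywhere decouples in $L^p$. Given $M$, $A$ and $\epsilon$, there are
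$\rho_0>0$ and $C$ with the following property. If \eqref{3.1} and
\eqref{3.2} hold with $\rho\le\rho_0$, and the Hessian of $\varphi$ has rank
at most $r$ everywhere, then
$$
\Dec(\varphi,W,\delta,A)\le C\delta^{-\epsilon}.
$$
\end{lemma}

\begin{proof}
Let $R=R(A_1)$. We claim that there are $\rho_0,\theta_*>0$ such that, if
$\rho\le\rho_0$, each $\psi=\psi_{z,\eta}$ satisfies
\begin{equation}\label{3.5}
\Dec(\psi,RB,\theta,A_1)\le\theta^{-\epsilon}
\quad\text{for some }\theta\in[\theta_*,\tfrac12].
\end{equation}

If not, there are rescaled functions $\psi_i$, arising from data with
$\rho_i\to0$, for which the inequality fails for all
$\theta\in[1/i,\frac12]$. By Lemma \ref{L6}(2) we may pass to a subsequence
along which $\psi_i$ converges in $C^{a_n+1}$ on compact sets to a polynomial
$P$. We may also assume that the rescaled flags converge. Then $P$ is convex
on $\R^n$, its Hessian has rank at most $r$, and $P\in\PP_a$ by the first
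estimate in Lemma \ref{L6}(2). So $P$ decouples. Using this with exponent
$\epsilon/2$, we can fix $\theta\le\frac12$ with
$$
\Dec(P,RB,\theta/2,4A_1)\le\theta^{-\epsilon}.
$$
For large $i$ we have $|\psi_i-P|\le\theta/2$ and
$|d_{\psi_i}-d_P|\le\theta/2$ on $RB$. A subset of $RB$ which is
$\theta$-separated for $\psi_i$ is then $\theta/2$-separated for $P$. Over
$RB$, the set $\tau(u,A_1\theta)$ for $\psi_i$ lies in the set
$\tau(u,2A_1\theta)$ for $P$. Hence
$\Dec(\psi_i,RB,\theta,A_1)\le\theta^{-\epsilon}$. This contradiction proves
the claim.

Now let $X$ and $f_x$ be as in the definition of
$\Dec(\varphi,W,\delta,A)$. We show that for $z\in W$, $\eta\ge\delta$ and
$X'\subset X\cap W(z,\eta)$,
\begin{equation}\label{3.6}
\Big\|\sum_{x\in X'}f_x\Big\|_p\le C_0(\eta/\delta)^\epsilon
\Big(\sum_{x\in X'}\|f_x\|_p^2\Big)^{1/2}.
\end{equation}
If $\eta<A\delta/\theta_*$, then $\#X'$ is bounded by Lemma \ref{L6}(3). This
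gives \eqref{3.6} and fixes $C_0$. We continue by induction on the integer
part of $\log_2(\eta/\delta)$.

Suppose $\eta\ge A\delta/\theta_*$, and take $\theta$ from \eqref{3.5} for
$\psi_{z,\eta}$. Then $A\delta\le\theta\eta\le\eta/2$. Choose a maximal
$\theta\eta$-separated set $Y\subset X'$, and partition $X'$ into sets
$X_y\subset W(y,\theta\eta)$, $y\in Y$. Let $g_y=\sum_{x\in X_y}f_x$. If
$x\in X_y$ and $(w,t)$ is in the Fourier support of $f_x$, then
$d(w,x)\le\theta\eta$. So \eqref{3.4} gives
$$
d(w,y)\le A_1\theta\eta,\qquad d(w,z)\le A_1\eta .
$$
Thus $\widehat{g_y}$ is supported in $\tau(y,A_1\theta\eta)$. By Lemma
\ref{L6}(1) this support lies over $z+RLB$, a set which also contains $Y$.
Therefore (a) and \eqref{3.5} give
$$
\Big\|\sum_{y}g_y\Big\|_p\le\theta^{-\epsilon}
\Big(\sum_y\|g_y\|_p^2\Big)^{1/2}.
$$
Applying the induction hypothesis to each $g_y$, with $\theta\eta$ in place
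of $\eta$, yields \eqref{3.6} with the same $C_0$.

Finally $W=W(z_0,1)$ if $M\rho^2\le1$, so the lemma is the case $\eta=1$.
\end{proof}

We now verify the hypothesis of Lemma \ref{L7}. This is where the subspaces
$E_\ell$ enter.

\begin{lemma}\label{L8}
A convex polynomial whose Hessian has rank at most $r$ everywhere decouples
in $L^p$ for $2\le p\le p_r$.
\end{lemma}

\begin{proof}
Suppose a convex polynomial $P$ is not strictly convex. Then it is affine on
a segment, hence on a line $x_0+\R v$, say with slope $c$. The inequality
$$
P(x_0+sv)\ge P(x)+\nabla P(x)\cdot(x_0+sv-x),\qquad s\in\R,
$$
forces $\partial_vP(x)=c$ for every $x$. So, up to a linear function, $P$ is
constant in the direction $v$. Repeating this, we write $P$ as a linear
function plus a strictly convex polynomial in $r'$ variables. The gradient of
the latter is injective and so has open image. By Sard's theorem its Hessian
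is invertible somewhere, and hence $r'\le r$. Affine functions decouple
trivially. In view of (b), it is therefore enough to prove that for all $n$
and $a$,
\begin{equation}\label{3.7}
\text{every $P\in\PP_a$ decouples in $L^p$ for $2\le p\le p_n$.}
\end{equation}
We use induction on $a_1+\dots+a_n$, allowing $n$ to vary. Let $P\in\PP_a$,
with flag $(V_j)$.

If $P$ is not strictly convex, choose a basis adapted to the flag which
contains the vector $v$ above. The restriction of $P$ to the span of the
other basis vectors lies in $\PP_{a'}$, where $a'$ is $a$ with one entry
removed. The induction hypothesis and (b) apply.

Assume from now on that $P$ is strictly convex. For each $z$ the sets
$E_\ell(z)$ are subspaces, since
$P_z(s(v+w))\le\frac12P_z(2sv)+\frac12P_z(2sw)$. They decrease from
$E_1(z)=\R^n$ to $\{0\}$. Define integers $2\le b_1\le\dots\le b_n$ by
$$
\dim E_\ell(z)=\#\{j\mid b_j>\ell\},
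$$
and write $b(z)=(b_1,\dots,b_n)$. For $0\ne v\in V_j$, the polynomial
$s\mapsto P_z(sv)$ is nonzero and has degree at most $a_j$. Hence
$V_j\cap E_{a_j}(z)=\{0\}$. So $\dim E_{a_j}(z)\le n-j$, that is,
$$
b_j\le a_j\qquad\text{for all }j .
$$

\emph{We first show that $P$ decouples over any compact set $K$ on which
$b(z)\ne a$.} Fix $z\in K$ and let $b=b(z)$. Choose a basis with
$E_\ell(z)=\operatorname{span}\{e_j\mid b_j>\ell\}$ for all $\ell$, and let
$U_j=\operatorname{span}\{e_1,\dots,e_j\}$. Then
$U_j\cap E_{b_j}(z)=\{0\}$. By compactness of the unit sphere,
$$
\sum_{m=2}^{b_j}|\partial_v^mP(x)|\ge c>0
$$
for unit vectors $v\in U_j$ and all $x$ near $z$. Hence the Taylor polynomial
of degree $b_j$ of $s\mapsto P_x(sv)$ has maximum modulus at least
$c's^{b_j}$ on $[0,s]$, for $s\le1$. The remainder is $O(s^{b_j+1})$, and
$P_x(sv)$ increases for $s\ge0$. It follows that
$$
P_x(h)\ge c''|h|^{b_j}\qquad
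\text{for small $h\in U_j$ and $x$ near $z$.}
$$
So \eqref{3.1} and \eqref{3.2} hold with $b$ in place of $a$, with a fixed
$M$, for all small $\rho$ and all $\delta$. Since $\sum b_j<\sum a_j$, every
polynomial in $\PP_b$ decouples. Given $A$ and $\epsilon$, Lemma \ref{L7}
with $r=n$ provides $\rho_z>0$ such that
$$
\Dec(P,z+\rho_zB,\delta,A)\le C_z\delta^{-\epsilon},\qquad0<\delta\le1 .
$$
Cover $K$ by finitely many balls $z+\frac12\rho_zB$. If $x$ is in one of them
and $\delta$ is small, then $\tau(x,A\delta)$ lies over $z+\rho_zB$ by (d).
The remaining $\delta$ are covered by (c). Thus $P$ decouples over $K$.

\emph{It remains to consider the case where $b(z)=a$ for some $z$.} We may
assume $z=0$, $P(0)=0$ and $\nabla P(0)=0$. For each value $m$ among the
$a_j$, let $j(m)=\#\{j\mid a_j\le m\}$ and
$$
F_m=V_{j(m)}\cap E_{m-1}(0).
$$
Counting dimensions gives $\dim F_m\ge\#\{j\mid a_j=m\}$. For $v\in F_m$ the
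polynomial $P(sv)$ has degree at most $m$ and is $O(|s|^m)$, so
$P(sv)=s^mP(v)$. In particular $F_m\cap E_m(0)=\{0\}$, whereas
$F_{m'}\subset E_m(0)$ for $m'>m$. So the spaces $F_m$ are independent, and
there is a basis of $\R^n$ with $e_j\in F_{a_j}$. In the corresponding
coordinates, convexity gives
$$
0\le P(x)\le\frac1n\sum_jP(nx_je_j)\le C\sum_j|x_j|^{a_j}
\qquad\text{for all }x\in\R^n .
$$
The polynomials $t^{-1}P(t^{1/a_1}x_1,\dots,t^{1/a_n}x_n)$, $0<t<\infty$, are
therefore uniformly bounded on the unit cube. Letting $t\to0$ and
$t\to\infty$, we see that each monomial $x^\alpha$ of $P$ satisfies
$\sum\alpha_j/a_j=1$.

Let $k$ be the number of $a_j$ equal to $2$, and write $x=(x',x'')$ with
$x'\in\R^k$. Then
$$
P(x)=q(x')+\sum_{i\le k}x_ig_i(x'')+Q(x''),
$$
where $q$ is a positive definite quadratic form. The $g_i$ have no constant
or linear terms, because $1/a_j<\frac12$ for $j>k$. Convexity in $x''$ says
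that $\sum x_i\nabla^2g_i+\nabla^2Q\ge0$ for all $x'\in\R^k$. Hence
$\nabla^2g_i\equiv0$, and so $g_i\equiv0$. After a linear change of $x'$,
$$
P(x)=|x'|^2+Q(x'').
$$
If $k=n$, the theorem of Bourgain and Demeter applies. Let $k<n$, and suppose
$\nabla^2Q(x'')=0$. By homogeneity $\nabla^2Q$ vanishes on the orbit of $x''$
under the dilations. So $\nabla Q$ is constant on this orbit and equals
$\nabla Q(0)$, which forces $x''=0$. Thus the Hessian of $P$ has rank greater
than $k$ wherever $x''\ne0$. Since $E_2(x)$ is the kernel of this Hessian,
$b(x)\ne a$ at such points. By the first part, $P$ decouples over every
compact set disjoint from $\{x''=0\}$. Lemma \ref{L5} completes the proof of
\eqref{3.7}.
\end{proof}

We can now prove Theorem \ref{T1}. Fix an integer
$\nu\ge\max(6,n,6n/\epsilon)$ and let $a=(\nu,\dots,\nu)$. Choose $M\ge1$ so
that \eqref{3.1} holds on $3B$. We may assume that $\delta$ is small, since
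otherwise a bounded number of small cubes will do. Put
$$
\rho=\delta^{3/\nu}.
$$
Let $W$ be a ball centered in $B$ whose radius is a fixed multiple of $\rho$.
For small $\delta$ this radius is at most $\delta^{2/\nu}$. So \eqref{3.2}
holds trivially on $W$, for any flag, with $\delta$ replaced by any number in
$[\delta^2,1]$. Hence Lemma \ref{L6} applies on $W$ for all
$\eta\ge\delta^2$. By Lemmas \ref{L7} and \ref{L8}, for fixed $0<c\le1$ and
$A\ge1$,
\begin{equation}\label{3.8}
\Dec(\varphi,W,c\delta,A)\le C\delta^{-\epsilon/2}.
\end{equation}

Let $\{z_i\}$ be a maximal subset of $B$ with Euclidean distances at least
$\rho$. The balls $W_i=z_i+\rho B$ cover $B$, and their number is
$O(\rho^{-n})=O(\delta^{-\epsilon/2})$. Let $Y_i$ be a maximal
$c\delta$-separated subset of $W_i$. With $R=R(1)$, and with $L_{y,c\delta}$
defined relative to $W_i$, put
\begin{equation}\label{3.9}
T_y=y+L_{y,c\delta}[-2R,2R]^n,\qquad y\in Y_i .
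\end{equation}
By \eqref{3.3} we can fix $c$ so small that every $T_y$ is $\delta$-flat. By
Lemma \ref{L6}(1), the concentric parallelepipeds of half the size already
cover $W_i$.

Let $W_i^*=z_i+(1+6\sqrt nR)\rho B$. This ball contains each $T_y$ with
$y\in Y_i$, and also each $T_{y'}$, $y'\in Y_{i'}$, which meets such a $T_y$.
Only boundedly many $i'$ can occur. If $T_y$ meets $T_{y'}$, then
$d(y,y')\le A_1\delta$ by \eqref{3.4} on $W_i^*$. By Lemma \ref{L6}(3), only
boundedly many $y'\in Y_{i'}$ satisfy this. So each parallelepiped meets
boundedly many others.

Finally, $N_\delta(T_y)\subset\tau(y,\delta)\cap(W_i^*\times\R)$. Hence
\eqref{3.8} on $W_i^*$ gives \eqref{1.1} for the family
$\{T_y\mid y\in Y_i\}$, with constant $C\delta^{-\epsilon/2}$. Summing over
$i$ by the Cauchy--Schwarz inequality finishes the proof. Since $A$ is
arbitrary in \eqref{3.8}, the same argument allows Fourier supports in
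$N_{A\delta}(T_y)$ for any fixed $A$. \qed

\section{Proof of Theorem \ref{T2}}

If $\delta$ is bounded below, $B$ is covered by boundedly many $\delta$-flat
sets. The family then has $O(N)$ members and the estimate is trivial. So let
$\delta$ be small, and keep the balls $W_i$ of section 3.

Use a smooth partition of unity at scale $\rho$, subordinate to the balls
$W_i^*$, in the first $n$ frequency variables. This writes
$f_S=\sum_if_{S,i}$, where $\|f_{S,i}\|_p\le C\|f_S\|_p$ and $f_{S,i}$ has
Fourier support in $N_\delta(S\cap W_i^*)$. It suffices to estimate
$\sum_Sf_{S,i}$ for one $i$, with $\epsilon/2$ in place of $\epsilon$.

For each $S$ meeting $W_i^*$ choose $y_S\in S\cap W_i^*$. Let
$\eta=\delta/A_1$, and choose a maximal $\eta$-separated set $Y$ among the
points $y_S$. Assign each $S$ to a $y\in Y$ with $d(y_S,y)\le\eta$. By Lemma
\ref{L6}(3), the points $y_S$ assigned to $y$ lie in one $\delta$-flat set.
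So at most $N$ sets are assigned to $y$. By \eqref{3.4}, the sum $g_y$ of the
corresponding $f_{S,i}$ has Fourier support in $\tau(y,A_1\delta)$. Now
\eqref{3.8} and the Cauchy--Schwarz inequality give
$$
\Big\|\sum_yg_y\Big\|_p\le C\delta^{-\epsilon/2}
\Big(\sum_y\|g_y\|_p^2\Big)^{1/2}
\le C\delta^{-\epsilon/2}N^{1/2}\Big(\sum_S\|f_S\|_p^2\Big)^{1/2}.
$$

The necessity of $p\le p_r$ comes from the usual focusing example. Suppose
the Hessian has rank $r$ at an interior point $z$. Choose coordinates
$y=(y',y'')$, $y'\in\R^r$, so that $\nabla^2_{y'}\varphi$ is positive
definite near $z$. Let $y_j'$ run through a grid of mesh $\delta^{1/2}$ in a
small fixed neighborhood of $z'$, and let
$$
S_j=\{|y'-y_j'|\le c\delta^{1/2},\ |y''-z''|\le c\delta\}.
$$
For small $c$ these sets are $\delta$-flat, and any $\delta$-flat set meets
boundedly many of them. Let $\widehat{f_j}$ be a nonnegative bump of integral
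$1$, adapted to a parallelepiped in $N_\delta(S_j)$ with $r$ sides comparable
to $\delta^{1/2}$ and $n-r+1$ sides comparable to $\delta$. Then
$$
\|f_j\|_p^p\sim\delta^{-r/2-(n-r+1)} .
$$
On the set where $|x'|,|t|\le c$ and $|x''|\le c/\delta$ we have
$|\sum_jf_j(x,t)|\ge c'\delta^{-r/2}$. So the constant in the decoupling
inequality is at least a multiple of $\delta^{-r/4+(r+2)/(2p)}$. This is a
negative power of $\delta$ when $p>p_r$. \qed

\section{Proof of Theorem \ref{T3}}

Let $m$ be the degree of $P$. For a unit vector $e$, the function
$s\mapsto\partial_e^2P(x+se)$ is a nonnegative polynomial of degree $m-2$.
Its leading coefficient is $m(m-1)P(e)$, which is bounded below. Hence
$$
d(x,x+se)=s\int_0^s\partial_e^2P(x+\sigma e)\,d\sigma\ge cs^m
$$
for all $x$ and $s>0$, with some $0<c\le1$. So the points $k/N$, $|k|\le N$,
form a $\delta$-separated subset of $B$, where $\delta=cN^{-m}$.

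Let $\Phi$ be a Schwartz function on $\R^{n+1}$ with Fourier support in the
unit ball and $|\Phi|\ge1$ on $[0,2\pi]^{n+1}$. The function
$$
f_k(x,t)=c_ke^{i(k\cdot x/N+tP(k/N))}\Phi(\delta x,\delta t)
$$
has Fourier support in $\tau(k/N,A\delta)$ for a fixed $A$, and
$\|f_k\|_p=C|c_k|\delta^{-(n+1)/p}$. Let $I$ be the norm to be estimated.
Restricting to $[0,2\pi/\delta]^n\times[0,N^m]$ and using periodicity in $x$,
we find
$$
\Big\|\sum_kf_k\Big\|_p\ge c'\delta^{-(n+1)/p}I .
$$
Lemma \ref{L8}, with exponent $\epsilon/m$, now gives the theorem. \qed

\section{Proof of Theorem \ref{T4}}

Bounded frequencies contribute a convolution with a kernel which is
integrable uniformly for $0\le t\le1$. By a dyadic decomposition and a
partition of unity, it suffices to prove the bound
$$
C\lambda^{(n-1)(1/2-1/p)-1/p+\epsilon}\|f\|_p
$$
when $e^{it\varphi(D)}$ is composed with a smooth cutoff to $\lambda B_0$.
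Here $\lambda$ is large and $B_0$ is a fixed ball whose triple avoids the
origin. By interpolation we need only consider $p=p_{n-1}$ and $p=\infty$.

Identify $B_0$ with $B$ by an affine map. Apply the construction of section 3
with $r=n-1$, $\delta=1/\lambda$ and $\nu$ large. Let $\mathcal T$ be the
resulting family \eqref{3.9}. Each of the bodies $G$ contains a ball of
radius $c\delta^{1/2}$. It also contains a segment of length $\rho$, because
$\varphi$ is linear on rays. So $|T|\ge c\rho\delta^{(n-1)/2}$ for
$T\in\mathcal T$, and by bounded overlap
$$
\#\mathcal T\le C\lambda^{(n-1)/2+3/\nu}.
$$

Let $\chi_T$ be a bump adapted to $T$ which equals $1$ on the concentric half
of $T$. Order $\mathcal T$ and set
$\beta_T=\chi_T\prod_{T'<T}(1-\chi_{T'})$. Then $\sum\beta_T=1$ on $B_0$.
Only boundedly many factors matter in each product, so the inverse Fourier
transforms of the $\beta_T$ are bounded in $L^1$. Let $f$ now include the
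cutoff, and put $f_T=\beta_T(D/\lambda)f$. Interpolation between $p=2$ and
$p=\infty$ gives
$$
\Big(\sum_T\|f_T\|_p^p\Big)^{1/p}\le C\|f\|_p .
$$

Choose a Schwartz function $\gamma$ with $|\gamma|\ge1$ on $[0,1]$ and
Fourier support in $[-1,1]$. Let $u_T=\gamma(t)e^{it\varphi(D)}f_T$. After
dilation by $1/\lambda$, its Fourier support lies in $N_\delta(T)$. In the
coordinates $u$ of \eqref{3.9}, the phase $\lambda\varphi$ equals $c\psi(u)$
plus an affine function. By Lemma \ref{L6}(2), $\psi$ has bounded derivatives
up to order $n+1$ on the double of $T$. So $e^{it\varphi(D)}$ acts on $f_T$
through a kernel of $L^1$ norm $O((1+|t|)^{n+1})$, and hence
$\|u_T\|_p\le C\|f_T\|_p$.

For $p=\infty$, the triangle inequality gives
$\|\sum u_T\|_\infty\le C\,\#\mathcal T\,\|f\|_\infty$. For $p=p_{n-1}$,
Theorem \ref{T1} and H\"older's inequality give
$$
\Big\|\sum_Tu_T\Big\|_p\le
C\lambda^{\epsilon/2}(\#\mathcal T)^{1/2-1/p}\|f\|_p .
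$$
At this exponent
$\frac{n-1}2(\frac12-\frac1p)=(n-1)(\frac12-\frac1p)-\frac1p$. Taking $\nu$
large gives the two required bounds. \qed

\section{Appendix}

Suppose $\varphi$ is smooth and convex only on the cube $[-1,1]^n$, with
Hessian of rank at most $r$. We show that the conclusion of Theorem \ref{T1}
holds for a covering of the cube by parallelepipeds contained in it.

Divide $[-1,1]$ into two end intervals of length $c\delta$ and
$O(\log(2/\delta))$ inner intervals. We can arrange that the concentric
dilates of the inner intervals by the factor $3\sqrt n$ lie in $[-1,1]$ and
have bounded overlap. Products of these intervals divide the cube into
$O(\log^n(2/\delta))$ boxes. By the Cauchy--Schwarz inequality it suffices to
treat each box $J$.

On $J$, replace every variable which ranges over an end interval by the
nearby endpoint. If $c$ is small, this changes $\varphi$ and $d$ by at most
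$\delta/2$. If no variable remains, $J$ is itself $\delta$-flat. Otherwise
rescale each remaining interval to $[-n^{-1/2},n^{-1/2}]$. We obtain a convex
function on the ball of radius $3$ in the remaining variables. Its Hessian
has rank at most $r$, and its derivatives are bounded independently of $J$
and $\delta$.

Apply Theorem \ref{T1} to this function with $\delta/2$ in place of $\delta$,
allowing neighborhoods of thickness $2\delta$ as at the end of section 3.
Undo the scaling, and multiply the resulting parallelepipeds by the end
intervals. These products are $\delta$-flat for $\varphi$, they cover $J$,
and they satisfy \eqref{1.1} by (b). They lie in the box obtained by dilating
the inner sides of $J$, so the whole family has bounded overlap. \qed

\end{document}
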